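\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\parskip=\smallskipamount

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\NN}{\mathcal N}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{Spectrally rigid covers of hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed hyperbolic manifold of dimension two or three has a finite cover which is determined up to isometry, among all closed Riemannian manifolds, by its Laplace spectrum. The manifold is not assumed to be arithmetic or generic. It follows that every such manifold has a cofinal tower of covers, none of which has an isospectral partner.
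\end{abstract}

\maketitle

\section{Introduction}

Two closed Riemannian manifolds are \emph{isospectral} if their Laplace operators on functions have the same eigenvalues with the same multiplicities. A manifold is \emph{spectrally rigid} if every closed Riemannian manifold isospectral to it is isometric to it. Deciding which manifolds are spectrally rigid is the basic problem of inverse spectral geometry. We consider it for hyperbolic surfaces and hyperbolic $3$-manifolds.

The first hyperbolic manifolds which are not spectrally rigid were found by Vign\'eras \cite{V}, using quaternion orders. Sunada \cite{S} then showed how to find such manifolds among the finite covers of a given one. McReynolds \cite{M} and Linowitz \cite{L} constructed pairs of infinite towers of covers which are isospectral and non-isometric at every stage, the former by Sunada's method and the latter by that of Vign\'eras.

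Much less is known in the other direction. Wolpert \cite{W} proved that a generic hyperbolic surface is determined by its spectrum, but this says nothing about a given surface, and closed hyperbolic $3$-manifolds have no moduli. Reid \cite{R1} and Chinburg, Hamilton, Long and Reid \cite{CHLR} proved that the spectrum of an \emph{arithmetic} hyperbolic $2$- or $3$-manifold determines its commensurability class. Reid has asked whether the same is true without arithmeticity; see \cite{R2}. Recently Katz and McReynolds \cite{KMc} proved that principal congruence surfaces coming from quaternion algebras of type number one are spectrally rigid, under mild conditions on the level. In dimension three they obtain the same conclusion from the complex length spectrum.

Our main result applies to every commensurability class.

\begin{theorem}\label{thm:main}
Every closed hyperbolic manifold of dimension two or three has a spectrally rigid finite cover.
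\end{theorem}

Thus Reid's question has a positive answer for a suitable cover of any manifold, even with isometry in place of commensurability. We do not settle the question for the given manifold itself, and we give no bound for the degree of the cover.

Call a tower $\cdots\to M_2\to M_1\to M$ of finite covers \emph{cofinal} if every finite cover of $M$ is covered by some $M_i$. The following consequence should be compared with the towers of \cite{L,M}.

\begin{theorem}\label{thm:towers}
Let $M$ be a closed hyperbolic manifold of dimension two or three.
\begin{enumerate}
\item $M$ has a cofinal tower of spectrally rigid finite covers.
\item If every finite cover of $M$ is isospectral to some finite cover of a closed Riemannian manifold $N$, then $M$ and $N$ are commensurable.
\end{enumerate}
\end{theorem}

The length of a closed geodesic does not usually reveal its homology class, but it does reveal the eigenvalues of its holonomy modulo a prime $p$. We construct a cover on which these two invariants agree: modulo $p$, an element $\gamma$ has eigenvalues $\pm\mu^{\pm\omega(\gamma)}$, where $\omega$ is an integral cohomology class. An isospectral manifold must then carry a matching invariant. The class $\omega$ is chosen so that a geodesic which is nearly as short as possible, for its value of $\omega$, consists of a bounded number of long windings around one closed geodesic, joined by short arcs. The trace of such an element determines the arcs, and the arcs determine the group.

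As in \cite{KMc}, we use congruences satisfied by traces. The use of Galois conjugates of lengths and of generic elements comes from \cite{CHLR} and from Prasad and Rapinchuk \cite{PR}. Cornelissen and Peyerimhoff \cite{CP} use homology to detect isometry between covers of a common orbifold, taking the spectra of twisted Laplacians as additional data. Lemma \ref{lem:gap} is the familiar gap principle for lacunary polynomials \cite{Le}. The construction of the covers rests on the theorems of Kahn and Markovic \cite{KM}, Agol \cite{A}, Haglund and Wise \cite{HW}, and Salehi Golsefidy and Varj\'u \cite{SV}.

\section{Traces of Fuchsian and Kleinian groups}\label{sec:traces}

Let $n\in\{2,3\}$ and $X=\mathbf H^n$, and let $G$ be $\PGL_2(\mathbb R)$ or $\PGL_2(\mathbb C)$ accordingly. A torsion-free orientation-preserving lattice lifts to $\SL_2$, and we use such lifts to speak of entries and traces. Identities between group elements are understood in $G$. Let $A\subset X$ be the line from $0$ to $\infty$ and let $o\in A$ be its point of height one. The stabilizer $\NN$ of $A$ in $G$ consists of the maps $z\mapsto cz^{\pm1}$. We write $|g|=d(o,go)$, and $\ell(g)$ for the translation length. A matrix is \emph{full} if its four entries are non-zero. If $A$ is an axis of a torsion-free cocompact lattice, then every element of the lattice which does not preserve $A$ is full.

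If a closed hyperbolic $n$-manifold $N$ has first positive eigenvalue $\lambda_1$ and systole at least $\varepsilon$, then
\begin{equation}\label{eq:diam}
\diam N=O_\varepsilon(\log(2+\vol N)).
\end{equation}
Indeed, Buser's inequality \cite{Bu} bounds the Cheeger constant below, so balls grow exponentially until they fill half of $N$. Recall also that $\pi_1N$ is generated by its elements with $|g|\le2\diam N+1$.

We need two results on a finitely generated group $\Theta\subset\GL_m(\Q)$ whose Zariski closure has a simply connected semisimple identity component $\mathbf G$.
\begin{itemize}
\item (Strong approximation \cite{N,We}.) If $\Theta\subset\mathbf G$, then $\Theta$ maps onto $\mathbf G(\FF_p)$ for all large $p$.
\item (Expansion \cite{SV}.) The Cayley graphs of the reductions of $\Theta$ modulo large primes, with respect to fixed generators, form a family of expanders.
\end{itemize}
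After restriction of scalars these apply to any finitely generated subgroup of $\SL_2(\Qb)^m$ none of whose projections is virtually solvable. In that case $\mathbf G$ is a form of a product of copies of $\SL_2$, by Goursat's lemma.

In dimension three the length does not determine the trace, and we need a substitute. If $g\in\SL_2(\mathbb C)$ has eigenvalues $\nu^{\pm1}$ and trace $t$, put
\[
f_g(Y)=\prod(Y-\nu^{\pm1}\bar\nu^{\pm1})=Y^4-t\bar t\,Y^3+(t^2+\bar t^2-2)Y^2-t\bar t\,Y+1 .
\]
Then $e^{\ell(g)}$ is a root of $f_g$, and $f_g$ determines the set $\{\pm t,\pm\bar t\}$. Let $L\ni t$ be a number field stable under complex conjugation. A loxodromic $g$ is \emph{generic over $L$} if $[L(\nu,\bar\nu):L]=4$. In this case $f_g$ is irreducible over $L$.

\begin{lemma}\label{lem:generic}
Let $\Lambda\subset\SL_2(L)$ be a lattice in $\SL_2(\mathbb C)$. Every coset of a finite index subgroup of $\Lambda$ contains another such coset, all of whose elements are generic over $L$.
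\end{lemma}

\begin{proof}
For $\lambda$ in a finite index subgroup, the pairs $(\lambda,\bar\lambda)$ are Zariski dense in $\SL_2\times\SL_2$. By strong approximation they fill $\SL_2(\FF_l)^2$ modulo a prime of $L$ above a large, completely split prime $l$. We may therefore require $t^2-4$ to be a non-residue and $\bar t^2-4$ to be a non-zero residue. Then $t^2-4$, its complex conjugate, and their product are non-squares in $L$.
\end{proof}

From now on we fix a closed orientable manifold $M=\Gamma\bs X$. Choose $a\in\Gamma\setminus\{1\}$ as follows. If $n=3$, let $L$ be the number field generated by the traces of $\Gamma$ and their complex conjugates, and take $a$ generic over $L$. If $n=2$, take $a$ with transcendental trace if this is possible, and arbitrary otherwise. Conjugate $\Gamma$ so that
\[
a=\operatorname{diag}(\mu,\mu^{-1}),\qquad|\mu|>1,
\]
and so that some full element has upper right entry $1$. Let $R$ be the ring generated by the entries of $\Gamma$, and let $E$ be its fraction field. Either $E$ is a number field, or $\mu$ is transcendental.

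In the second case we regard $E$ as a function field in one variable in which $\mu$ is non-constant. In both cases $E$ has a logarithmic Weil height $h$, we have $h(\mu)>0$, and the entries of $\gamma\in\Gamma$ have height $O(1+|\gamma|)$.

Fix a homomorphism $\phi:R\to\Qb$ inducing a faithful representation $\rho:\Gamma\to\SL_2(\Qb)$. If $E$ is a number field we take the inclusion. Otherwise we take a real algebraic point of $\operatorname{Spec}R$ close to the given real point; this works because Fuchsian representations form an open set.

\begin{lemma}\label{lem:primes}
After replacing $a$ by a power, there is an infinite set $\mathcal P$ of odd primes $p$, each with an embedding $\Qb\subset\Qb_p$, such that:
\begin{enumerate}
\item the reduction $\zeta\in\overline\FF_p$ of $\phi(\mu)^2$ has odd order $q\gg p^{1/3}$;
\item if $n=3$, then $L\cap\mathbb R\subset\Q_p$, Frobenius acts on $L$ as complex conjugation, $\bar\mu\equiv\mu^p$, and $\mu^{p^2+1}\equiv1$.
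\end{enumerate}
\end{lemma}

\begin{proof}
If $n=2$, take the primes which split completely in the field generated by $\phi(R)$ and are not $1$ modulo $2^j$. They have positive density for large $j$, and we replace $a$ by $a^{2^j}$. If $n=3$, the Galois group of $L(\mu,\bar\mu)$ over $L\cap\mathbb R$ contains an element acting by $\mu\mapsto\bar\mu\mapsto\mu^{-1}$ and as complex conjugation on $L$. Take the primes of degree one with this Frobenius element. Then $q$ divides the odd number $(p^2+1)/2$.

In both cases we have $\gg x/\log x$ primes up to $x$. Only $O(x^{2/3})$ primes divide $\prod_{m\le x^{1/3}}(\phi(\mu)^{2m}-1)$, so most of ours have $q\ge p^{1/3}$.
\end{proof}

These properties survive when $a$ is replaced by a further power. The sign $\equiv$ denotes equality over $\overline\FF_p$. We always take $p\in\mathcal P$ large, and implied constants never depend on $p$. We put
\[
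\tau=\lceil\log p\rceil .
\]
For $n=3$ we record that
\begin{equation}\label{eq:irr}
f_{a^m}\equiv(Y-1)^4\ \text{ if }q\mid m,\qquad f_{a^m}\text{ is irreducible over }\FF_p\ \text{ if }q\nmid m.
\end{equation}
Indeed, the root $\mu^{m(1+p)}$ has order dividing $p^2+1$. It lies in $\FF_{p^2}$ only if its square is $1$, and $q$ is prime to $p+1$.

\section{Covers derived from walls and congruences}\label{sec:covers}

Choose a convex cocompact subgroup $P\subset\Gamma$ whose limit set separates $0$ from $\infty$ in $\partial X$ and which preserves the two sides. For $n=2$ we take $P$ cyclic. For $n=3$ we take a quasi-Fuchsian surface group, which exists by \cite{KM}; see \cite{BW}. Let $W$ be the closed $1$-neighborhood of the convex hull of the limit set of $P$. Fix a $P$-invariant Lipschitz function $\kappa:X\to[0,1]$ which equals $1$ on the component of $X\setminus W$ facing $\infty$ and $0$ on the other.

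Two convex cocompact subgroups of $\Gamma$ with disjoint limit sets have finite index subgroups which generate a convex cocompact free product \cite{G}. Shrinking $P$ and replacing $a$ by a power, we may assume that $H_0=P*\langle a\rangle$ is such a subgroup of $\Gamma$. The element $a$ will not change again.

Let $D$ be the group of $c\in E^\times$ having a positive power in $\langle\mu^2\rangle$. It lies in the unit group of a finitely generated domain, so it is finitely generated and $D/\langle\mu^2\rangle$ is finite. Let $\mathcal T$ be a set of maps $z\mapsto cz$ representing the non-trivial classes of this quotient. No element of $\mathcal T$ lies in $H_0$.

\begin{lemma}\label{lem:H}
After shrinking $P$, there are $b\in\Gamma$ and an integer $e\ge2$ such that $H=P*\langle a\rangle*\langle b\rangle$ is a convex cocompact subgroup of $\Gamma$, and:
\begin{enumerate}
\item if $b^+$ is the attracting point of $b$ and $t\in\mathcal T$, then $tb^+$ is not in the limit set $\partial H$;
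\item if $g\in H$ and $d(W,gW)\le2\ell(a)$, then $g\in Pa^mP$ with $|m|<e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Pairs of fixed points of elements of $\Gamma$ are dense in $\partial X\times\partial X$. We can therefore choose $b$ with $b^+$ and $b^-$ in distinct $H_0$-orbits outside $\partial H_0$, and with $tb^+\notin\partial H_0\cup H_0b^+\cup H_0b^-$ for all $t\in\mathcal T$. Take small discs $U^\pm$ about $b^\pm$ and replace $b$ by a high power. By Klein's combination theorem, $H=H_0*\langle b\rangle$ is convex cocompact and $\partial H\subset\partial H_0\cup H_0U^+\cup H_0U^-$. This gives (1).

Only finitely many double cosets $PgP\subset H$ satisfy $d(W,gW)\le2\ell(a)$. Write their representatives in normal form, with no first or last syllable in $P$. Replace $P$ and $\langle b\rangle$ by finite index subgroups which contain none of the syllables that occur. This gives (2) and preserves (1).
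\end{proof}

Convex cocompact subgroups of $\Gamma$ are separable and are retracts of finite index subgroups; see \cite{LR} for $n=2$ and \cite{A,HW} for $n=3$. Let $\pi:\Gamma_1\to H$ be such a retraction. Since $a$ has no proper root in $H$, the stabilizer of $A$ in $\Gamma_1$ is $\langle a\rangle$. Put $Q=P*\langle b\rangle$. Define
\[
\theta:H=Q*\langle a\rangle\longrightarrow\SL_2(\Qb)^e\rtimes\ZZ/e\ZZ
\]
by sending $Q$ to the first coordinate by $\rho$, and $a$ to the cyclic shift. Our congruence conditions will refer to the representation
\[
\Psi=(\rho,\ \rho\pi,\ \theta\pi)
\]
of $\Gamma_1$. Strong approximation and expansion apply to its image.

Let $\beta$ be a high power of $b$ for which $\Psi(\beta)$ lies in the identity component $\mathbf G$. By Lemma \ref{lem:H}(1) we have $t\beta A\notin HA$ for $t\in\mathcal T$. The elements of $\Gamma_1$ taking $A$ to $t\beta A$ form at most one coset of $\langle a\rangle$. By separability we may therefore shrink $\Gamma_1$, keeping $H\subset\Gamma_1$, so that
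\begin{equation}\label{eq:asym}
t\beta A\notin\Gamma_1A\qquad(t\in\mathcal T).
\end{equation}

All choices so far are independent of $p$. Now define
\[
\Gamma_p=\{\gamma\in\Gamma_1:\Psi(\gamma)\equiv\Psi(a)^m\text{ for some }m\},\qquad P_p=P\cap\Gamma_p,
\]
and let $\chi:\Gamma_p\to\ZZ/q\ZZ$ be the homomorphism $\gamma\mapsto m$. We call the sets $\gamma W$, indexed by $\gamma\in\Gamma_p/P_p$, the \emph{walls}.

\begin{lemma}\label{lem:walls}
There are constants $c_1,c_2>0$ such that:
\begin{enumerate}
\item distinct lines of $\Gamma_pA$ are at distance at least $c_1\tau$;
\item if points $x,x'$ of distinct walls satisfy $d(x,x')\le2\ell(a)$, then for some $g\in\Gamma_p$ both walls are indexed by elements of $g\langle a\rangle$, and $x,x'$ are at distance less than $c_2$ from $gA$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gamma\in\Gamma_p\setminus\langle a\rangle$. Multiplying on both sides by powers of $a$, we may assume that $|\gamma|\le d(A,\gamma A)+2\ell(a)$. The matrix $\rho(\gamma)$ is not diagonal, but its reduction is. One of its entries therefore has height $\gg\log p$, which proves (1).

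For (2), suppose that $\gamma\in\Gamma_p\setminus P_p$ and $d(W,\gamma W)\le2\ell(a)$. Then $\gamma\in PgP$, with $g$ in a fixed finite subset of $\Gamma_1$. From $\rho(\gamma)\equiv\rho\pi(\gamma)$ we get $\rho(g)\equiv\rho\pi(g)$. Hence $g=\pi(g)\in H$ when $p$ is large. By Lemma \ref{lem:H}(2), $\gamma=y_1a^my_2$ with $y_i\in P$ and $0<|m|<e$. As $\theta(\gamma)$ reduces to a pure shift, $\rho(y_1)\equiv\rho(y_2)\equiv1$, and so $y_1,y_2\in P_p$. The two walls are thus indexed by $y_1$ and $y_1a^m$. Finally, $P\cap a^mPa^{-m}=1$, so these groups have disjoint limit sets, and $W$ and $a^mW$ come within $2\ell(a)$ of each other only in a compact set.
\end{proof}

Define a locally finite sum
\[
u(x)=\sum_{g\in\Gamma_p/P_p}\bigl(\kappa(g^{-1}x)-\kappa(g^{-1}o)\bigr).
\]
It is Lipschitz uniformly in $p$, because $\Gamma_p/P_p$ injects into $\Gamma/P$. Its differential is $\Gamma_p$-invariant and vanishes off the walls. Modulo $\ZZ$, the function $u$ itself is $\Gamma_p$-invariant. Hence
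\[
u(\gamma x)=u(x)+\omega(\gamma)
\]
for a homomorphism $\omega:\Gamma_p\to\ZZ$, and $\omega(\gamma)=O(\ell(\gamma))$.

\begin{proposition}\label{prop:runs}
We have $\omega(a)=1$. If $\gamma\in\Gamma_p$ satisfies $|\gamma|-\ell(a)|\omega(\gamma)|\le K\tau$, then
\[
\gamma=a^{m_0}b_1a^{m_1}\cdots b_ja^{m_j}
\]
with $b_i\in\Gamma_p$, $j=O_K(1)$ and $|b_i|=O_K(\tau)$.
\end{proposition}

\begin{proof}
Every point of $A$ is within $\ell(a)$ of a wall $a^iW$. By Lemma \ref{lem:walls}, no other wall meets $A$. So $\omega(a)=\sum_i(\kappa(a^{i+1}o)-\kappa(a^io))=1$.

The closed $c_2$-neighborhoods of the lines of $\Gamma_pA$ are disjoint convex tubes. Suppose that $[o,\gamma o]$ meets $j+1$ of them, and let $r_1,\dots,r_j\gg\tau$ be the lengths of the segments between them. Choose $g_i\in\Gamma_p$ and $m_i\in\ZZ$ so that the geodesic enters the $i$th tube within $O(1)$ of $g_io$ and leaves it within $O(1)$ of $g_ia^{m_i}o$. We take $g_0=1$ and $g_ja^{m_j}=\gamma$. Put $b_i=(g_{i-1}a^{m_{i-1}})^{-1}g_i$. Then $\gamma$ has the stated form, $|b_i|=r_i+O(1)$, and
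\[
|\gamma|\ge\ell(a)\sum|m_i|+\sum r_i-O(j+1).
\]
By Lemma \ref{lem:walls}(2), the $i$th segment meets at most $1+r_i/(2\ell(a))$ walls, and each contributes at most $1$ to the change in $u$. Therefore $\ell(a)|\omega(b_i)|\le r_i/2+O(1)$. We obtain $K\tau\ge\frac12\sum r_i-O(j+1)$, and both bounds follow from $r_i\gg\tau$.
\end{proof}

Our covers are defined by requiring the congruence character to agree with the cohomology class:
\[
\Delta_p=\{\gamma\in\Gamma_p:\chi(\gamma)=\omega(\gamma)\bmod q\},\qquad M_p=\Delta_p\bs X.
\]
The group $\Delta_p$ is normal in $\Gamma_p$ and contains $a$, and $\vol M_p\le p^{O(1)}$.

\begin{proposition}\label{prop:gap}
There is $\varepsilon>0$ such that $\lambda_1(M_p)\ge\varepsilon$ for all large $p\in\mathcal P$.
\end{proposition}

\begin{proof}
Covers of a closed manifold whose coset graphs are expanders have $\lambda_1$ bounded below \cite{Br}. Hence $\ker\chi\bs X$ and $\Gamma_p\bs X$ have $\lambda_1\ge\varepsilon_0>0$. Let $Z$ be the image of $W$ in $\Gamma_p\bs X$, and let $\overline Q$ be the reduction of $\rho(Q)$. Then $[P:P_p]\le|\overline Q|$, while $[\Gamma_1:\Gamma_p]\ge|\overline Q|^e$ and $|\overline Q|\to\infty$. So $Z$ occupies a proportion $o(1)$ of the volume.

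Decompose $L^2(M_p)$ under $\Gamma_p/\Delta_p$. It suffices to bound below the Rayleigh quotient $\eta$ of a function $\psi$ satisfying
\[
\psi(\gamma x)=\exp\bigl(2\pi ik(\chi(\gamma)-\omega(\gamma))/q\bigr)\psi(x),\qquad0<k<q.
\]
The function $|\psi|$ descends to $\Gamma_p\bs X$ and has Rayleigh quotient at most $\eta$. Comparing it with its mean, we see that $Z$ carries a proportion at most $2\eta/\varepsilon_0+o(1)$ of $\int|\psi|^2$. Now $\psi\exp(2\pi iku/q)$ descends to $\ker\chi\bs X$, where it has mean zero. Since $du$ is bounded and supported over $Z$, its Rayleigh quotient is $O(\eta)+o(1)$. This is at least $\varepsilon_0$, so $\eta$ is bounded below.
\end{proof}

\section{Spectrally rigid covers and towers}

The \emph{length set} of a manifold is the set of lengths of its closed geodesics, including the non-primitive ones, without multiplicities.

\begin{theorem}\label{thm:key}
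Let $\varepsilon>0$. The following holds for all sufficiently large $p\in\mathcal P$. Let $N$ be a closed hyperbolic $n$-manifold, orientable if $n=2$, with the same length set and volume as $M_p$ and with $\lambda_1(N)\ge\varepsilon$. Then $N$ is isometric to $M_p$.
\end{theorem}

We first deduce the results of the introduction from this theorem.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $M$ is orientable. Take $\varepsilon$ from Proposition \ref{prop:gap}, take $p$ large, and let $N$ be a closed Riemannian manifold isospectral to $M_p$. Then $N$ is connected and has the same dimension, volume and $\lambda_1$. In dimensions two and three the heat invariants detect constant curvature \cite{T}, so $N$ is hyperbolic. The spectrum of a closed hyperbolic manifold determines its length set \cite{DG}, and that of a closed hyperbolic surface determines whether it is orientable \cite{DR}. Theorem \ref{thm:key} now applies.
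\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:towers}]
Enumerate the finite covers of $M$. At stage $i$, apply Theorem \ref{thm:main} to a common cover of the previous stage and the $i$th cover in the list. This proves (1). For (2), apply the hypothesis to a spectrally rigid cover of $M$.
\end{proof}

\section{Proof of Theorem \ref{thm:key}}

Suppose that there is a counterexample $N_p$ for infinitely many $p$, and fix a non-principal ultrafilter on this set of primes. From now on numbers and group elements are sequences indexed by $p$. Statements about them are required to hold for almost all $p$, that is, on a set in the ultrafilter. A bounded sequence of integers is thus constant. Moreover, a property which holds for every sequence $g_p\in S_p$ holds, for almost all $p$, for every element of $S_p$.

Call $g$ \emph{short} if $|g|=O(\tau)$. The short elements of a group form a subgroup. By \eqref{eq:diam}, both $\Gamma_p\bs X$ and $N_p$ have diameter $O(\tau)$. Their groups therefore have short generators, and every conjugacy class has a representative with $|g|\le\ell(g)+O(\tau)$. Call $\gamma\in\Gamma_p$ \emph{tight} if $|\gamma|\le\ell(a)|\omega(\gamma)|+O(\tau)$.

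\subsection{Words containing large powers}
A \emph{scale} is a fixed positive integer power $\sigma$ of $\tau$. The sequences in $E$ of height $O(\sigma)$ form a field $F_\sigma$. The integer sequences, modulo those which are $O(\sigma)$, form an ordered $\Q$-vector space $V_\sigma$.

\begin{lemma}\label{lem:gap}
If $m_1,\dots,m_r$ are distinct in $V_\sigma$, then $\mu^{m_1},\dots,\mu^{m_r}$ are linearly independent over $F_\sigma$.
\end{lemma}

\begin{proof}
Otherwise we have a relation $\mu^{m_1}=\sum_{i>1}c_i\mu^{m_i}$ with $m_1>m_2>\cdots$. At each place with $|\mu|_v>1$ it gives $|\mu|_v^{m_1-m_2}\le\max|c_i|_v$, up to a bounded factor if $v$ is archimedean. Hence $(m_1-m_2)h(\mu)\le\sum h(c_i)+O(1)=O(\sigma)$, a contradiction.
\end{proof}

The ring generated by $F_\sigma$ and the $\mu^m$ is therefore graded by $V_\sigma$. Its part with degrees in a finitely generated subgroup is a Laurent polynomial ring over $F_\sigma$. We index rows and columns by signs, so that $a^m$ has diagonal entries $\mu^{\pm m}$, and we write $e_{\pm\pm}$ for the matrix units.

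A \emph{reduced word} at scale $\sigma$ is a product
\[
B_0a^{m_1}B_1\cdots a^{m_j}B_j,\qquad B_i\in\GL_2(F_\sigma),
\]
in which $j$ is independent of $p$, each $m_i$ is non-zero in $V_\sigma$, and $B_1,\dots,B_{j-1}$ are full. At any scale, a tight element is a reduced word with all $B_i\in\Gamma_p$. To see this, start from Proposition \ref{prop:runs}, absorb the powers $a^{O(\sigma)}$ into their neighbors, and merge two powers whenever the coefficient between them lies in $\langle a\rangle$. The other elements of $\Gamma_p$ are full.

\begin{lemma}\label{lem:normal}
Suppose that two reduced words
\[
B_0a^{m_1}\cdots a^{m_j}B_j\qquad\text{and}\qquad C_0a^{m'_1}\cdots a^{m'_{j'}}C_{j'}
\]
are equal in $G$, and that all $C_i$ lie in $\Gamma_p$. Then $B_0\cdots B_iA\in\Gamma_pA$ for $0\le i<j$.
\end{lemma}

\begin{proof}
Comparing determinants, the two matrices differ by a scalar in $F_\sigma$. Suppose that $j\ge1$. The components of highest and lowest degree of the first word have rank one, and their images are spanned by the two columns of $B_0$. Hence $j'\ge1$ and $C_0=B_0d$ with $d\in\NN$. In particular $B_0A=C_0A$.

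Multiply both words on the left by $B_0^{-1}$. The top degrees of the two rows differ by $2m_1$ in the first word. In the second they differ by $\pm2m_1'$, where $dad^{-1}=a^{\pm1}$. After moving a factor $a^{O(\sigma)}$ into $C_1$, we therefore have $da^{m'_1}=a^{m_1}d$. It follows that
\[
(B_0B_1)a^{m_2}\cdots B_j=(C_0C_1)a^{m'_2}\cdots C_{j'},
\]
and we conclude by induction.
\end{proof}

When the exponents are independent, equality of traces is enough.

\begin{proposition}\label{prop:trace}
Fix $k\ge3$. Let $g_1=1,g_2,\dots,g_{k+1}\in\SL_2(F_\sigma)$ be such that each $B_l=g_l^{-1}g_{l+1}$ is full. Put $s_l=\sigma^{l+1}$ and
\[
w=(g_1a^{s_1}g_1^{-1})\cdots(g_ka^{s_k}g_k^{-1})\,g_{k+1}=a^{s_1}B_1\cdots a^{s_k}B_k.
\]
If $\gamma\in\Gamma_p$ is tight and $\tr\gamma=\pm\tr w$, then there is $d\in\NN$ such that $dwd^{-1}$ is conjugate in $\Gamma_p$ to $\gamma^{\pm1}$, and $dg_lA\in\Gamma_pA$ for $1\le l\le k$.
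\end{proposition}

\begin{proof}
The $s_l$ are linearly independent in $V_\sigma$, so the $x_l=\mu^{s_l}$ are independent variables over $F_\sigma$. With indices modulo $k$,
\begin{equation}\label{eq:expand}
\tr w=\sum_{\epsilon\in\{\pm1\}^k}x_1^{\epsilon_1}\cdots x_k^{\epsilon_k}\prod_lB_l(\epsilon_l,\epsilon_{l+1}).
\end{equation}
Conjugate $\gamma$ in $\Gamma_p$ and reduce cyclically. Since \eqref{eq:expand} has more than two terms, we obtain $\gamma=a^{m_1}C_1\cdots a^{m_j}C_j$ with $j\ge2$, all $C_i\in\Gamma_p\cap\SL_2(F_\sigma)$ full, and all $m_i\ne0$ in $V_\sigma$.

We claim that $j=k$ and that there are $d_l\in\NN$ with
\begin{equation}\label{eq:claim}
a^{m_l}=d_la^{s_l}d_l^{-1},\qquad C_l=d_lB_ld_{l+1}^{-1}.
\end{equation}
Here we are allowed to invert $\gamma$, to permute it cyclically, and to move factors $a^{O(\sigma)}$ into the $C_i$. The claim gives $\gamma=d_1wd_1^{-1}$ and $d_1g_l=C_1\cdots C_{l-1}d_l$, which proves the proposition.

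\emph{Step 1: the exponents.} For a general linear form $\varphi$ on $V_\sigma$, a single term in the expansion of $\tr\gamma$ has largest $\varphi$-degree, and its coefficient is non-zero. Thus $\sum_i|\varphi(m_i)|=\sum_l|\varphi(s_l)|$ for all $\varphi$. Comparing the hyperplanes along which the two sides fail to be linear, we find that $m_i=r_is_{l(i)}$ in $V_\sigma$, with $r_i\in\Q$ and $\sum_{l(i)=l}|r_i|=1$. We say that $a^{m_i}$ has type $l(i)$. Conjugate each power with $r_i<0$ by an antidiagonal matrix, and absorb that matrix into the neighboring $C$'s. They remain full, so in proving \eqref{eq:claim} we may assume that all $r_i>0$.

\emph{Step 2: powers of one type are cyclically consecutive.} The coefficient of $x_l$ in \eqref{eq:expand} is an entry of $B_la^{s_{l+1}}\cdots a^{s_{l-1}}B_{l-1}$. We show that it is irreducible, even when roots of the variables are adjoined. An entry of such a product in one variable $x$ has the form $cx+c'x^{-1}$ with $cc'\ne0$, and has a simple prime factor. With a further variable $x$ it has the form $cUx+c'U'x^{-1}$, where $U,U'$ form a row of the previous product. These are coprime, and $U'$ has a simple prime factor by induction. Eisenstein's criterion gives irreducibility.

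On the other hand, the coefficient of $x_l$ in $\tr\gamma$ is a product, with one factor for each gap between cyclically successive powers of type $l$. Every gap which contains a power of another type gives a non-unit. So there is only one such gap.

\emph{Step 3: each type occurs once.} Write $\tr\gamma=\tr(SU)$, where the subword $S$ runs from the first to the last power of type $l$. Then $U=Ca^m\cdots a^{m'}C'$, and its first and last powers have different types because $k\ge3$. Choosing the signs of $\varphi$ on these two types, we find non-zero multiples of all four matrices $Ce_{\pm\pm}C'$ among the coefficients of $U$. These span the matrix algebra. By \eqref{eq:expand}, the entries of $S$ therefore involve only $x_l$ and $x_l^{-1}$. If $S$ contained two or more powers, the last being $a^{m_i}$, its upper right entry would have top degree $1-2r_i\in(-1,1)$ in $x_l$. Hence $j=k$, and we may assume that the $m_i$ are a permutation of the $s_l$.

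\emph{Step 4: the coefficients.} Regard the coefficient in \eqref{eq:expand} as a function $c(\epsilon_l,\epsilon_{l'})$ of two of the signs. The ratio $c(+,+)c(-,-)/(c(+,-)c(-,+))$ differs from $1$ exactly when $l$ and $l'$ are cyclically adjacent. So the two cyclic orders agree up to reversal. After inverting $\gamma$ if necessary, and normalizing signs as in Step 1, we have $m_l=s_l$.

Let $R_l$ be the entrywise quotient of $C_l$ by $B_l$. Then $\prod_lR_l(\epsilon_l,\epsilon_{l+1})$ does not depend on $\epsilon$. Taking the same ratios shows that $R_l(\epsilon,\epsilon')=\alpha_l(\epsilon)\alpha'_l(\epsilon')$ for some functions $\alpha_l,\alpha_l'$, and then $\alpha'_l\alpha_{l+1}$ is constant. Now $d_l=\operatorname{diag}(\alpha_l(+),\alpha_l(-))$ satisfies \eqref{eq:claim}.
\end{proof}

\subsection{A rigid configuration of axes}
Proposition \ref{prop:trace} determines a word only up to an element of $\NN$. The next result will remove this ambiguity.

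\begin{proposition}\label{prop:rigid}
There are a constant $k\ge3$, short elements $g_1=1,g_2,\dots,g_k\in\Gamma_p$ for which the lines $g_lA$ are distinct, and a group $J\subset G$, with the following properties.
\begin{enumerate}
\item $J=\Gamma_p\cup\Gamma_ps$ for some short $s\in\NN\cap\PGL_2(F_\tau)$, possibly $s=1$.
\item If $g\in G$ and $gg_lA\in\Gamma_pA$ for all $l$, then $g\in J$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathcal A$ be the set of lines $gA$ with $g\in\Gamma_p$ short. Choose $r=O(\tau)$ so that some line of $\Gamma_pA$ other than $A$ lies within $r$ of $A$. Let $\Xi\subset E^\times$ be the set of endpoints of all such lines. It is finite modulo $\langle\mu^2\rangle$. The abelian group $E^\times/D$ is torsion-free, so it has an invariant total order. Choose $\xi_+,\xi_-\in\Xi$ with largest and smallest image, lying on lines $A_+,A_-\in\mathcal A$.

Suppose that $t\in\NN$ takes $A_+$ and $A_-$ into $\Gamma_pA$. Then $t\xi_\pm\in\Xi$. If $tz=cz$, extremality gives $c\le1$ and $c\ge1$ in $E^\times/D$, so $c\in D$. If $tz=c/z$, it gives $c\in\xi_+\xi_-D$ in the same way. Thus $t$ lies in one of boundedly many cosets of $\langle a\rangle$. Choose representatives with $|t|\le\ell(a)$. They take $A_+$ into $\mathcal A$, so they lie in $\PGL_2(F_\tau)$.

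For each representative which does not take $\mathcal A$ into $\mathcal A$, choose a line of $\mathcal A$ witnessing this. Let the $g_lA$ consist of these lines, of $A$ and $A_\pm$, and of one more line of $\mathcal A$ if this is needed to make $k\ge3$. Let $\mathcal S$ be the set of short $t\in\NN$ with $t\mathcal A\subset\mathcal A$. It is closed under multiplication and finite modulo powers of $a$, so it is a group. By construction, (2) holds for $J=\Gamma_p\mathcal S$.

If $s\in\mathcal S$ and $g\in\Gamma_p$ is short, then $sgA=g'A$ with $g'\in\Gamma_p$ short, and $g'^{-1}sg\in\mathcal S$. As $\Gamma_p$ has short generators, $J$ is a group. It contains $\Gamma_p$ with finite index, and $JA=\Gamma_pA$.

For (1) it remains to show that $\mathcal S$ contains no $t\in\mathcal T$. Such a $t$ would commensurate $\Gamma$, so that $\Gamma_2=\Gamma_1\cap t^{-1}\Gamma_1t$ would be a fixed subgroup of finite index. By strong approximation, for large $p$ we can write $\beta=\gamma_2\gamma$ with $\gamma_2\in\Gamma_2$ and $\Psi(\gamma)\equiv1$. Then $\gamma\in\Gamma_p$, and
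\[
t\beta A=(t\gamma_2t^{-1})\,t\gamma A\in\Gamma_1A.
\]
This contradicts \eqref{eq:asym}.
\end{proof}

\subsection{Recovering the cohomology class from lengths}
Let $\Lambda$ be the orientation-preserving subgroup of $\pi_1N_p$. A \emph{partner} of $\lambda\in\Lambda$ is an element $\gamma\in\Delta_p$ with $\ell(\gamma)=\ell(\lambda)$. Every $\lambda$ has a partner. Call $\lambda$ \emph{moderate} if $\ell(\lambda)\le\tau^{O(1)}$.

\begin{proposition}\label{prop:hear}
The manifold $N_p$ is orientable. After reversing its orientation if necessary, there is an integer-valued function $\omega'$ on the moderate elements of $\Lambda$ such that:
\begin{enumerate}
\item $\omega'(\lambda\lambda')=\omega'(\lambda)+\omega'(\lambda')$ whenever all three terms are defined;
\item $|\omega'(\lambda)|=|\omega(\gamma)|$ for every partner $\gamma$ of $\lambda$, and if this number is non-zero then $\tr\lambda=\pm\tr\gamma$.
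\end{enumerate}
\end{proposition}

\begin{proof}
We first reduce $\Lambda$ modulo $p$. If $n=2$, then $\tr\lambda=\pm\tr\gamma\in R$ for each partner $\gamma$. Extend $R\to\overline\FF_p$ to a place of $\mathbb C$. Being finitely generated and irreducible with integral traces, $\Lambda$ is conjugate into $\SL_2$ of the valuation ring.

If $n=3$, conjugate $\Lambda$ into $\SL_2(L')$, where $L'\supset L$ is a number field stable under complex conjugation. If $\lambda$ is generic over $L'$, then $f_\lambda$ is irreducible and shares a root with $f_\gamma$, so $f_\lambda=f_\gamma$. By Lemma \ref{lem:generic}, the traces of $\lambda$ and $\bar\lambda$ are therefore integral in $\Qb_p$ on a coset of a finite index subgroup. This coset spans the matrix algebra and the trace form is non-degenerate, so $\Lambda$ and $\bar\Lambda$ are bounded in $\SL_2(\Qb_p)$. It follows that $\lambda\mapsto f_\lambda\in\Qb_p[Y]$ is continuous for the profinite topology, in which the generic elements are dense. Hence, for \emph{every} $\lambda\in\Lambda$,
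\begin{equation}\label{eq:all}
f_\lambda\in\ZZ_p[Y],\qquad f_\lambda\equiv f_{a^{m'}}\ \text{ for some }m'.
\end{equation}

In either dimension we obtain a finite image of $\Lambda$ in $\PSL_2(\overline\FF_p)$, in which all ratios of eigenvalues lie in $\langle\zeta\rangle$. This image has odd order, so it fixes a line, by Dickson's classification of the subgroups of $\PSL_2(\overline\FF_p)$. There is thus a homomorphism $\chi':\Lambda\to\ZZ/q\ZZ$ with
\[
(\tr\lambda)^2\equiv\zeta^{\chi'(\lambda)}+2+\zeta^{-\chi'(\lambda)}.
\]

Let $\gamma$ be a partner of $\lambda$ and put $m=\omega(\gamma)$. By the definition of $\Delta_p$ we have $\chi(\gamma)=m\bmod q$. If $n=2$, then $\chi'(\lambda)=\pm m$. If $n=3$, then $f_\lambda$ and $f_\gamma\equiv f_{a^m}$ are polynomials over $\ZZ_p$ with a common root. By \eqref{eq:irr} and \eqref{eq:all}, one of the following holds:
\begin{itemize}
\item $q\mid m$ and $\chi'(\lambda)=0$;
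\item $q\nmid m$, $\tr\lambda=\pm\tr\gamma$ and $\chi'(\lambda)=\pm m$;
\item $q\nmid m$, $\tr\lambda=\pm\overline{\tr\gamma}$ and $\chi'(\lambda)=\pm pm$.
\end{itemize}

If $\lambda$ is moderate, then $|m|\le\tau^{O(1)}$, whereas $q\gg p^{1/3}$. For $n=2$, let $\omega'(\lambda)$ be the unique lift of $\chi'(\lambda)$ to an integer of size $\tau^{O(1)}$. This proves the proposition in that case.

For $n=3$ we lift along the ring homomorphism $\ZZ[i]\to\ZZ/q\ZZ$ with $i\mapsto p$. Elements of its kernel have norm divisible by $q$, so there is again a unique lift $\omega'(\lambda)$ of size $\tau^{O(1)}$. It satisfies (1), is invariant under conjugation, and lies in $\ZZ\cup i\ZZ$. The elements with $|\lambda|\le\tau^{O(1)}$ form a group which meets every moderate conjugacy class. A group is not the union of two proper subgroups, so $\omega'$ takes all its values in $\ZZ$ or all in $i\ZZ$. In the second case replace $\Lambda$ by $\bar\Lambda$ and $\omega'$ by $\omega'/i$. This gives (2).

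Finally, $\Lambda$ contains an element $\lambda$ with partner $a^2$, namely the square of an element of $\pi_1N_p$ of length $\ell(a)$. Conjugating $\lambda$ by an orientation-reversing element of $\pi_1N_p$ would give an element of the same length and with trace $\pm\overline{\tr\lambda}$. By (2), $(\tr a^2)^2$ would be real. Then $f_{a^2}$ would have a root $\pm1$, contrary to \eqref{eq:irr}.
\end{proof}

Now $N_p=\Lambda\bs X$, and $\Lambda$ contains an element with partner $a$. We conjugate $\Lambda$, and change the sign of $\omega'$ if necessary, so that $a\in\Lambda$ and $\omega'(a)=1$. Choose a short full element $y\in\Lambda$, and conjugate by a diagonal matrix so that its upper right entry is $1$. Its entries remain of size $p^{O(1)}$, so it remains short.

\begin{lemma}\label{lem:height}
If $\lambda\in\Lambda$ and $|\lambda|=O(\sigma)$, then $\lambda\in\SL_2(F_\sigma)$.
\end{lemma}

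\begin{proof}
At least two of $\lambda,a\lambda,a^2\lambda$ have $\omega'\ne0$. By Proposition \ref{prop:hear} their traces lie in $F_\sigma$, and hence so do the diagonal entries of $\lambda$. In particular $y\in\SL_2(F_\tau)$. The diagonal entries of $y\lambda$ now give the other two entries of $\lambda$.
\end{proof}

\begin{lemma}\label{lem:realize}
Let $\lambda\in\Lambda$ be moderate, with $|\lambda|\le\ell(a)\omega'(\lambda)+O(\tau)$. Then there is $d\in\NN\cap\PGL_2(F_\tau)$, with $|d|\le\ell(a)$, such that $d\lambda d^{-1}$ is a tight element of $\Delta_p$.
\end{lemma}

\begin{proof}
Choose a scale with $|\lambda|=O(\sigma)$. Replacing $y$ by $y^{-1}$ if necessary, we may assume that $y^{-2}\lambda$ is full. With $s_l=\sigma^{l+1}$, put
\[
w=a^{s_1}(ya^{s_2}y^{-1})(y^2a^{s_3}y^{-2})\lambda\in\Lambda.
\]
Then $\omega'(w)=s_1+s_2+s_3+\omega'(\lambda)>0$ and $\ell(w)\le\ell(a)\omega'(w)+O(\tau)$. By Proposition \ref{prop:hear}, a suitable conjugate of a partner of $w$ is tight and has trace $\pm\tr w$. Proposition \ref{prop:trace} gives $d\in\NN$ with $dwd^{-1}\in\Delta_p$, with $\omega(dwd^{-1})=\pm\omega'(w)$, and with $dy^lA\in\Gamma_pA$ for $l=0,1,2$.

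Each $dy^lay^{-l}d^{-1}$ is then a $\Gamma_p$-conjugate of $a^{\pm1}$, and so lies in $\Delta_p$. Hence $d\lambda d^{-1}\in\Delta_p$, and
\[
\pm s_1\pm s_2\pm s_3+\omega(d\lambda d^{-1})=\pm\bigl(s_1+s_2+s_3+\omega'(\lambda)\bigr).
\]
Both $\omega(d\lambda d^{-1})$ and $\omega'(\lambda)$ are $O(\sigma)$, so they agree up to sign. Multiply $d$ on the left by a power of $a$ so that $|d|\le\ell(a)$. Then $d\lambda d^{-1}$ is tight. Moreover $dyA=gA$ with $g\in\Gamma_p$ short. So $d$ takes a point of $F_\tau^\times$ to another, and $d\in\PGL_2(F_\tau)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:key}}
It remains to find one conjugating element which works for all of $\Lambda$. Take $g_1,\dots,g_k$ and $J$ from Proposition \ref{prop:rigid}. Put $g_{k+1}=1$, $B_l=g_l^{-1}g_{l+1}$, $s_l=\tau^{l+1}$, and
\[
w=(g_1a^{s_1}g_1^{-1})\cdots(g_ka^{s_k}g_k^{-1})=a^{s_1}B_1\cdots a^{s_k}B_k\in\Delta_p .
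\]
This element is tight, and $\omega(w)=\sum s_l$. Since the length sets agree, $w$ is a partner of some $\lambda_0\in\Lambda$. After conjugating and inverting $\lambda_0$, we have
\[
|\lambda_0|\le\ell(w)+O(\tau),\qquad\omega'(\lambda_0)=\omega(w),\qquad\tr\lambda_0=\pm\tr w.
\]
For each short $x\in\Lambda$, Lemma \ref{lem:realize} applies to $\lambda_0x$. It gives an element $d_x$ and a tight element
\[
\gamma_x=d_x\lambda_0xd_x^{-1}\in\Delta_p.
\]
We will show that $d_xd_1^{-1}\in J$.

Apply Proposition \ref{prop:trace} at scale $\tau$ to $w$ and $\gamma_1$. By Proposition \ref{prop:rigid}(2), the resulting element of $\NN$ lies in $J$. Thus $\gamma_1^{\pm1}=v^{-1}wv$ for some $v\in J$. Since $|\gamma_1|\le\ell(w)+O(\tau)$ and $\ell(w)\to\infty$, the point $vo$ is within $O(\tau)$ of the axis of $w$.

The word $a^{s_1}B_1\cdots a^{s_k}B_k$ defines a polygonal path from $o$ to $wo$ with $2k$ sides. By thinness of polygons, the axis of $w$ lies within bounded distance of the $\langle w\rangle$-translates of this path. The sides coming from the $B_l$ have length $O(\tau)$. Therefore
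\[
v\in\langle w\rangle\,a^{s_1}B_1\cdots B_{l-1}a^m\,v_0
\]
for some $l$, some $0\le m<s_l$, and some short $v_0\in J$. Note that $v_0\in\PGL_2(F_\tau)$. By changing $v_0$ and $l$ we can arrange that either $m=0$, or neither $m$ nor $s_l-m$ is $O(\tau)$. Omitting $a^m$ if $m=0$, we get a reduced word at scale $\tau$,
\begin{equation}\label{eq:rotate}
\gamma_1^{\pm1}=v_0^{-1}a^{s_l-m}B_la^{s_{l+1}}\cdots a^{s_{l-1}}B_{l-1}a^mv_0 .
\end{equation}
The lines which Lemma \ref{lem:normal} attaches to this word, or to its inverse, are the lines $v_0^{-1}g_l^{-1}g_iA$ for $1\le i\le k$.

Now let $x\in\Lambda$ be short and put $t=d_xd_1^{-1}$. Then
\[
\gamma_x=t\,\gamma_1\,(d_1xd_x^{-1}),
\]
and the two outer factors lie in $\PGL_2(F_\tau)$. By \eqref{eq:rotate} the right side is a reduced word. The left side is tight, so it is a reduced word with coefficients in $\Gamma_p$. Lemma \ref{lem:normal} shows that $tv_0^{-1}g_l^{-1}$ takes every $g_iA$ into $\Gamma_pA$. By Proposition \ref{prop:rigid}(2), $t\in J$.

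The only $J$-conjugates of $\Delta_p$ are $\Delta_p$ and $\Delta_p'=s^{-1}\Delta_ps$. Hence
\[
\gamma_1\cdot d_1xd_1^{-1}=t^{-1}\gamma_xt\in\Delta_p\cup\Delta'_p .
\]
Every $J$-conjugate of $a$ is a $\Gamma_p$-conjugate of $a^{\pm1}$. So the normal closure of $a$ in $J$ lies in $\Delta_p\cap\Delta_p'$, and it contains $\gamma_1$. It follows that $d_1xd_1^{-1}\in\Delta_p\cup\Delta'_p$ for all short $x\in\Lambda$.

The short elements form a group, so $d_1$ conjugates all of them into the same one of $\Delta_p$ and $\Delta'_p$. Since $\Lambda$ has short generators, $d_1\Lambda d_1^{-1}$ is contained in that group for almost all $p$. The covolumes agree, so the two groups are equal. Thus $N_p$ is isometric to $M_p$, contrary to our assumption. \qed

\end{document}
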